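\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\W}{\mathcal W}
\newcommand{\LL}{\mathcal L}
\newcommand{\SG}{\mathfrak S}
\newcommand{\st}{\mathbf s}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[The prime number theorem for sum-level sets]{On the prime number theorem for sum-level sets of continued fractions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the arithmetic of the denominators in a sum-level set for regular continued fractions, that is, in one level of the Stern--Brocot tree. The first main result is a prime number theorem for Stern's diatomic sequence, together with cancellation of the Liouville function along it. The second extends this to the number-theoretical spin chain at every temperature down to the critical one. The third shows that, near the edge of the critical strip, Knauf's twisted partition functions converge in a half-plane exactly when the zeta function has no zeros in the corresponding half-plane. These results rest on an approximation theorem for weighted counts of continuants. As a last application we obtain an asymptotic formula in Zaremba's problem for almost all denominators, for alphabets containing $1$ and $2$ of dimension greater than $3/4$.
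\end{abstract}
\maketitle

\section{Introduction and statement of results}

A word $\omega=(a_1,\ldots,a_k)$ of positive integers determines a reduced fraction
\[
x(\omega)=\frac{p(\omega)}{q(\omega)}:=[a_1,\ldots,a_k],
\]
and a cylinder, the interval of numbers whose continued fraction expansion begins with $\omega$. Put
\[
\|\omega\|:=a_1+\cdots+a_k,\qquad \W_n:=\{\omega:\|\omega\|=n\}.
\]
The sum-level set $\mathcal C_n$ is the union of the cylinders of the $2^{n-1}$ words in $\W_n$. Kesseb\"ohmer and Stratmann \cite{KS} settled a conjecture of Fiala and Kleban \cite{FK} by proving
\begin{equation}\label{KS}
\Leb(\mathcal C_n)\sim 1/\log_2 n .
\end{equation}
A cylinder has length comparable to $q(\omega)^{-2}$, so \eqref{KS} is a statement about the size of the denominators in $\W_n$. The present paper is about their prime factors.

The conjecture of Fiala and Kleban arose from the spin chains of Knauf \cite{Kn1} and of Kleban and \"Ozl\"uk \cite{KO}. In Knauf's chain the energy of a configuration is the logarithm of a Stern--Brocot denominator, and his programme \cite{Kn2} was to explain the apparent randomness of arithmetic functions by treating them as observables of the chain. We determine the behaviour of the two basic observables, the indicator function of the primes and the Liouville function $\lambda$.

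For $n\ge2$ each fraction arises from two words of $\W_n$. Listing each fraction once, one finds for $n=2,3,4,5$ the denominators
\[
2;\qquad 3,3;\qquad 4,5,5,4;\qquad 5,7,8,7,7,8,7,5 .
\]
These are the terms $\st(3),\st(5),\st(7),\ldots$ of Stern's diatomic sequence, defined by
\[
\st(0)=0,\quad \st(1)=1,\quad \st(2j)=\st(j),\quad \st(2j+1)=\st(j)+\st(j+1).
\]
A typical denominator of level $n$ has size $X=e^{(\alpha+o(1))n}$, where $\alpha=0.396212\ldots$ (see \cite{BDS}). Hence the level contains only about $X^{1.749}$ of the roughly $X^2$ fractions of that height. Our first main result counts the primes in this sparse family.

\begin{thm}\label{thm1}
As $N$ tends to infinity,
\[
\#\{j\le N:\st(j)\text{ is prime}\}\sim\frac{\pi^2\log2}{6\alpha}\,\frac N{\log N}
\qquad\text{and}\qquad
\sum_{1\le j\le N}\lambda(\st(j))=o(N).
\]
\end{thm}

The constant equals $2.877\ldots$. In the language of the spin chain, Theorem \ref{thm1} concerns infinite temperature. At inverse temperature $\beta$, put
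\[
Z_n(\beta):=\sum_{\omega\in\W_n}q(\omega)^{-\beta},\qquad P(\beta):=\lim_{n\to\infty}\frac1n\log Z_n(\beta).
\]
Up to the substitution $\beta=2t$, this is the Stern--Brocot pressure function. It is convex, non-increasing and differentiable on $\R$, positive for $\beta<2$ and zero for $\beta\ge2$ (\cite{KS07}, \cite[Section 6]{KS}). Also, $P'(0)=-\alpha$. Let $\mathbb P_{n,\beta}$ be the probability measure on $\W_n$ with weights $q(\omega)^{-\beta}/Z_n(\beta)$, and let $\mathbb E_{n,\beta}$ be its expectation. Write $\Lambda'(q):=\log q$ if $q$ is prime, and $\Lambda'(q):=0$ otherwise.

\begin{thm}\label{thm2}
For each $\beta\in[0,2]$ there is $c>0$ such that
\[
\mathbb E_{n,\beta}\,\Lambda'(q)=\zeta(2)+O(\epsilon_n),\qquad \mathbb E_{n,\beta}\,\lambda(q)=O(\epsilon_n),
\]
where $\epsilon_n=e^{-c\sqrt n}$ for $\beta<2$ and $\epsilon_n=e^{-c\sqrt{\log n}}$ for $\beta=2$. Moreover, for $\beta<2$,
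\[
\mathbb P_{n,\beta}(q\text{ is prime})\sim\frac{\zeta(2)}{|P'(\beta)|\,n}.
\]
\end{thm}

Our third theorem concerns Knauf's twisted partition functions
\[
\widetilde Z_n(s):=1+\frac12\sum_{2\le\|\omega\|\le n}\frac{\lambda(q(\omega))}{q(\omega)^{s}} .
\]
For $\re s>2$ they converge, by dominated convergence, to
\begin{equation}\label{limit}
\sum_{q\ge1}\frac{\lambda(q)\varphi(q)}{q^{s}}=\frac{\zeta(s)\,\zeta(2s-2)}{\zeta(s-1)\,\zeta(2s)} .
\end{equation}
Knauf \cite{Kn2} observed numerically that the approximation persists when $s-1$ enters the critical strip. Convergence for $\re s>3/2$ would imply the Riemann hypothesis. The converse is not a formal matter, since $\widetilde Z_n$ is truncated by level and not by denominator. We prove the following results in this converse direction.

\begin{thm}\label{thm3}
\begin{enumerate}
\item There is $\Theta_0<1$ such that, for each $\Theta\in[\Theta_0,1)$, the sequence $(\widetilde Z_n)$ converges locally uniformly in $\re s>1+\Theta$ if and only if $\zeta$ has no zero in $\re s>\Theta$.
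\item Let $\Theta\in[1/2,1)$. If no Dirichlet $L$-function has a zero in $\re s>\Theta$, then $(\widetilde Z_n)$ converges locally uniformly in $\re s>(4+2\Theta)/3$.
\end{enumerate}
\end{thm}

The recent preprint \cite{OAI} establishes the hypothesis of (2) for $\Theta=7/8$, which gives convergence for $\re s>23/12$. None of our proofs uses that preprint. The generalised Riemann hypothesis gives $\re s>5/3$. We do not reach Knauf's value $3/2$.

The main tool is Theorem \ref{main}. It says that a weighted count of the words with denominator $q$ equals $\varphi(q)/q$ times a smooth function, up to an error which saves a power on average over $q$. We prove it by the circle method, following the strategy which Bourgain and Kontorovich \cite{BK} introduced for Zaremba's conjecture, and which was refined in \cite{FrK,Hu,Ka1,Ka2,MOW}. These works treat finite alphabets and obtain lower bounds by counting in specially constructed subsets. To our knowledge, the weakest assumption on the Hausdorff dimension under which they give a positive proportion of denominators is Kan's $\delta>0.7748\ldots$ \cite{Ka2}. Here we need an asymptotic formula for the full count, with infinitely many digits and complex weights. Our minor arc estimate combines the geometry of rational points in the plane with a non-divergence estimate for lattices, and for finite alphabets it only requires $\delta>3/4$. The consequence for Zaremba's problem is given in Section \ref{Dio}.

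\section{Sum-level sets, continuants, and admissible weights}

Throughout, $e(x):=e^{2\pi ix}$, the length of a vector is Euclidean, and $\mu$ is the M\"obius function.

\subsection{Words in terms of matrices}
For $\omega=(a_1,\ldots,a_k)$, with $k=0$ allowed, put
\[
g_a:=\begin{pmatrix}0&1\\1&a\end{pmatrix},\qquad
g_\omega:=g_{a_1}\cdots g_{a_k}=\begin{pmatrix}p'&p\\q'&q\end{pmatrix}.
\]
Here $p=p(\omega)$ and $q=q(\omega)$. With $\mathbf e:=(0,1)^T$, define
\[
u(\omega):=g_\omega\mathbf e=(p,q)^T,\qquad v(\omega):=g_\omega^T\mathbf e=(q',q)^T .
\]
Both vectors are primitive, each comes from at most two words, and reversing $\omega$ interchanges them. The cylinder of $\omega$ is the image of $[0,1]$ under $g_\omega(x):=(p'x+p)/(q'x+q)$. It has length $1/(q(q+q'))$, and $|g_\omega'|\le q^{-2}$. With $\gamma:=(1+\sqrt5)/2$, we have the standard relations
\begin{gather}
q(\sigma\tau)=v(\sigma)\cdot u(\tau),\qquad q(\sigma)q(\tau)\le q(\sigma\tau)\le2q(\sigma)q(\tau),\label{mult}\\
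q(\omega)\ge2^{(k-1)/2},\qquad \|\omega\|\le q(\omega)\le\gamma^{\|\omega\|}.\label{size}
\end{gather}

\subsection{$\W_n$ in terms of Stern's sequence}\label{stern}
Let $n\ge2$. The fractions $\st(j)/\st(2^{n-1}+j)$, for $0\le j\le2^{n-1}$, form the Stern--Brocot sequence of order $n-1$ in increasing order. Those with odd $j$ are exactly the fractions $x(\omega)$ with $\omega\in\W_n$ (see \cite[Sections 1 and 3]{BDS}).

\subsection{Admissible weights}
A function $w$ on $\N$ is extended to words by $w(\omega):=\prod_iw(a_i)$. Given $\rho:\N\to[0,1]$ and $\beta\ge0$, we call
\[
m(\omega):=\rho(\omega)q(\omega)^{-\beta}
\]
the mass of $\omega$. The mass of a set of words is the sum of their masses. It is invariant under reversal, and $2^{-\beta}m(\sigma)m(\tau)\le m(\sigma\tau)\le m(\sigma)m(\tau)$.

\begin{defn}
The pair $(\rho,\beta)$ is \emph{admissible} if the following hold.
\begin{itemize}
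\item[(A1)] $\rho(1),\rho(2)>0$, $m(a)\ll a^{-2}$ for $a\in\N$, and $m(\N^k)\asymp1$ for $k\ge0$.
\item[(A2)] There are $\delta,\delta'\in(1/2,1]$ with $\kappa_0:=\delta+3\delta'-3>0$ such that
\[
m(\omega)\ll q(\omega)^{-2\delta},\qquad \sum_{q(\omega)\ge Y}m(\omega)^2\ll Y^{-2\delta'} .
\]
\end{itemize}
\end{defn}

\begin{lem}\label{basic}
Let $(\rho,\beta)$ be admissible, and let $\mathcal F$ be a set of words none of which is a prefix of another.
\begin{enumerate}
\item For $Y\ge2$ we have $\sum_\omega m(\omega)q(\omega)^{-1/\log Y}\ll\log Y$. In particular, $m\{q\le Y\}\ll\log Y$.
\item $m(\mathcal F)\ll1$.
\item Let $Y>0$. If all $\omega\in\mathcal F$ satisfy $q(\omega)\ge Y$, and all $x(\omega)$ lie in one interval of length $O(Y^{-2})$, then $m(\mathcal F)\ll Y^{-2\delta}$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from (A1) and \eqref{size}. For (2) we may assume that $\mathcal F$ is finite. Extending its words in all possible ways to a common length $k$ gives $m(\mathcal F)\ll m(\N^k)$.

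In (3) we may assume $Y>1$. Let $\sigma a$ be the shortest prefix of $\omega\in\mathcal F$ with denominator at least $Y$. By (2), the words of $\mathcal F$ with this prefix have mass
\[
\ll m(\sigma a)\ll q(\sigma)^{-2\delta}a^{-2}\ll Y^{2-2\delta}q(\sigma a)^{-2}.
\]
The cylinders of these prefixes have disjoint interiors, have length at most $Y^{-2}$, and meet the given interval. Hence $\sum q(\sigma a)^{-2}\ll Y^{-2}$.
\end{proof}

The next lemma connects admissible weights with the sum-level sets.

\begin{lem}\label{adm}
Let $\beta\in[0,2]$ and $\rho(a):=e^{-aP(\beta)}$. Then $(\rho,\beta)$ is admissible. Moreover, $m(\W_n)\gg1$ if $\beta<2$, and $m(\W_n)\gg1/\log n$ if $\beta=2$.
\end{lem}

\begin{proof}
For $\beta=2$ the mass of a word is comparable to the length of its cylinder. So (A1) holds, (A2) holds with $\delta=\delta'=1$, and the last assertion follows from \eqref{KS}.

Let $\beta<2$. For $z\in(0,1)$ put $Y_k(z):=\sum_{\omega\in\N^k}z^{\|\omega\|}q(\omega)^{-\beta}$. By \eqref{mult} there is $y(z)$ with $y(z)^k\le Y_k(z)\le2^\beta y(z)^k$. The function $\log y$ is strictly increasing and convex in $\log z$, hence continuous. The series $\sum_{k\ge1}Y_k(z)=\sum_{n\ge1}Z_n(\beta)z^n$ has radius of convergence $e^{-P(\beta)}<1$. Therefore $y(e^{-P(\beta)})=1$, and (A1) follows.

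By \eqref{size} we have $P(\beta)\ge\log2-\beta\log\gamma$, and thus
\[
m(\omega)\le q(\omega)^{-\beta-P(\beta)/\log\gamma}\le q(\omega)^{-\log2/\log\gamma}\le q(\omega)^{-4/3}.
\]
So we can take $\delta=2/3$. We claim that $\delta'=4/5$ is allowed, which gives $\kappa_0=1/15$. It suffices that $\sum_\omega m(\omega)^2q(\omega)^{8/5}<\infty$, and hence that
\[
G(\beta):=2P(\beta)-P(2\beta-8/5)>0 .
\]
For $\beta\ge8/5$ we have $G(\beta)\ge P(\beta)>0$. On $[0,8/5]$ the function $G$ is non-decreasing, because $P$ is convex. It remains to consider $G(0)$.

In passing from $\W_n$ to $\W_{n+1}$, each vector $(p,q)$ is replaced by $(p,p+q)$ and $(q,p+q)$. For $F(p,q):=p^2+q^2+\frac85pq$ we have
\[
F(p,p+q)+F(q,p+q)=\tfrac{23}5(p^2+q^2)+\tfrac{36}5pq\le\tfrac{23}5F(p,q).
\]
Hence $P(-2)\le\log\frac{23}5$. Convexity gives $P(-8/5)\le\frac15\log2+\frac45\log\frac{23}5<\log4=2P(0)$, as required.

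Finally, each word of length $n$ has a prefix $\sigma a$ with $\|\sigma\|=n-j$ and $a\ge j\ge1$. Since $\sum_{a\ge j}m(a)\ll m(j)$, we obtain
\[
1\ll m(\N^n)\ll\sum_{j=1}^n\ \sum_{\|\sigma\|=n-j}m(\sigma)m(j)\ll m(\W_n).\qedhere
\]
\end{proof}

\subsection{The approximation theorem}
Put $\SG(q):=\zeta(2)\varphi(q)/q$. This function has mean value $1$.

\begin{thm}\label{main}
Let $(\rho,\beta)$ be admissible. There is $\eta>0$ with the following property. Fix a word $\omega_0$, possibly empty. For $w:\N\to\mathbb C$ with $|w|\le\rho$, put
\[
A(q):=q^{-\beta}\sum_{\tau:\ q(\omega_0\tau)=q}w(\omega_0\tau).
\]
Then for each $X\ge2$ there is $M\in C^1[X,2X]$ such that
\[
|M|+X|M'|\ll\frac{\log X}X\qquad\text{and}\qquad\sum_{X\le q<2X}\bigl|A(q)-\SG(q)M(q)\bigr|\ll X^{-\eta}.
\]
The implied constants do not depend on $w$ or $X$.
\end{thm}

\section{Proof of Theorem \ref{main}}

We may assume that $X$ is large. Let $B:=X^\eps$, where $\eps>0$ will be chosen at the end. By (A1) and Lemma \ref{basic}(1), the words with $q<2X$ which contain a digit larger than $B$ have mass $O(B^{-1}\log^2X)$. Hence we may assume that $w(a)=0$ for $a>B$. We write $f\lesssim g$ if $f\ll_\eps B^Cg$ for some $C$ independent of $\eps$. In particular, $\log X\lesssim1$.

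Fix a smooth function $\psi$, supported in $[1/2,4]$ and equal to $1$ on $[1,2]$, and put
\[
S(\theta):=\sum_qA(q)\psi(q/X)e(\theta q).
\]

\subsection{The minor arcs}
Let $\mathcal B$ be the set of words with $q\le4X$ and all digits at most $B$. The first lemma treats a real condition and a congruence condition at opposite ends of a word, a device which is also used in \cite{Ka1}.

\begin{lem}\label{nc}
Let $r\in\N$, $K\ge1$, $\mathbf n\in\Z^2$, and let $I$ be an interval of length $\lesssim1/K$. Consider the words $\tau\in\mathcal B$ such that $q(\tau)\ge\sqrt{rK}/(50B)$, $x(\tau)\in I$, and $u(\tau)$ is congruent to a multiple of $\mathbf n$ modulo $r$. Their mass is $\lesssim(rK)^{-\delta}$.
\end{lem}

\begin{proof}
We may assume that $|I|\le1/K$. Put $Y_1:=\sqrt K/(100B)$ and $Y_3:=\sqrt r/(100B)$. Let $\tau_1$ be the shortest prefix of $\tau$ with $q(\tau_1)\ge Y_1$. Then $q(\tau_1)\le\max(1,2BY_1)\le\sqrt K$, so the rest of $\tau$ has denominator at least $Y_3$. Let $\tau_3$ be the shortest suffix of this rest with $q(\tau_3)\ge Y_3$, and write $\tau=\tau_1\tau_2\tau_3$.

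The point $x(\tau_1)$ lies within $Y_1^{-2}$ of $I$. By Lemma \ref{basic}, the possible $\tau_1$ have mass $O(Y_1^{-2\delta})$ and the possible $\tau_2$ have mass $O(\log X)$.

Given $\tau_1$ and $\tau_2$, there are at most two choices for $\tau_3$. Indeed, $\tau_3$ is empty if $Y_3\le1$. Otherwise $q(\tau_3)<\sqrt r$, and $u(\tau_3)$ is a multiple of $g_{\tau_1\tau_2}^{-1}\mathbf n$ modulo $r$. The determinant of two such vectors is divisible by $r$ and smaller than $r$ in modulus, so they coincide. Since $m(\tau_3)\ll Y_3^{-2\delta}$, the lemma follows.
\end{proof}

Consider the lattice
\[
L_r(\tau):=\{\mathbf z\in\Z^2:\mathbf z\cdot u(\tau)\equiv0\bmod r\}.
\]
It has covolume $r$, so its shortest non-zero vector has length $\ell_r(\tau)\le2\sqrt r$. The next lemma is a non-divergence estimate in the spirit of \cite{KLW}.

\begin{lem}\label{nd}
Let $r\in\N$ and $H\ge1$. The words $\tau\in\mathcal B$ with $q(\tau)\ge\sqrt r/(50B)$ and $\ell_r(\tau)\le2\sqrt r/H$ have mass $\lesssim H^{-2\delta}\le H^{-1}$.
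\end{lem}

\begin{proof}
We may assume that $H\ge200B$. Let $\mathbf z_0$ be a shortest vector of $L_r(\tau)$. For the factorisation $\tau=\tau_1\tau_2$ in which $\tau_1$ has length $j$, put $\mathbf z_j:=g_{\tau_1}^T\mathbf z_0$. This is a primitive vector of the lattice $L_r(\tau_2)=g_{\tau_1}^TL_r(\tau)$, and $|\mathbf z_{j+1}|\le2B|\mathbf z_j|$.

We have $|\mathbf z_0|\le\sqrt r/(100B)<|u(\tau)|$. As $u(\tau)$ is primitive, it follows that $\mathbf z_0\cdot u(\tau)\ne0$. So the last $\mathbf z_j$, whose second coordinate is $\mathbf z_0\cdot u(\tau)$, has length at least $r$. Take the first $j$ with $|\mathbf z_j|\ge\sqrt r/(4B)$. Then $j\ge1$ and $|\mathbf z_j|<\sqrt r/2$. A lattice of covolume $r$ does not contain two independent vectors this short. Hence $\pm\mathbf z_j$ is determined by $\tau_2$.

From $|\mathbf z_j|\le2q(\tau_1)|\mathbf z_0|$ we get $q(\tau_1)\ge H/(16B)$. Also,
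\[
|\det(\mathbf z_j,v(\tau_1))|=|\det(\mathbf z_0,\mathbf e)|\le2\sqrt r/H .
\]
Thus the sine of the angle between $\mathbf z_j$ and $v(\tau_1)$ is at most $128B^2/H^2$. The fraction of the reversal of $\tau_1$ therefore lies in an interval of length $\lesssim H^{-2}$ determined by $\tau_2$. By Lemma \ref{nc}, with modulus $1$ and $K=H^2$, these $\tau_1$ have mass $\lesssim H^{-2\delta}$. Summing over $\tau_2$ costs a factor $O(\log X)$.
\end{proof}

For $Q,K\in\{1,2,4,\ldots\}$ define
\[
\mathfrak N(Q,K):=\{b/r+y:\ Q\le r<2Q,\ (b,r)=1,\ K\le1+X|y|<2K\}\subset\R/\Z .
\]

\begin{prop}\label{minor}
If $q(\omega_0)<QK\le2\sqrt X$, then
\[
X\int_{\mathfrak N(Q,K)}|S(\theta)|^2\,d\theta\lesssim(QK)^{-\kappa_0}.
\]
\end{prop}

\begin{proof}
Put $V:=Q^{3/2}K$ and $U:=X/V$. Then $q(\omega_0)<V\le X/2$ and $U\ge\sqrt QK/4$. Write each word which contributes to $S$ as $\sigma\tau$, where $\sigma$ is its shortest prefix with $q(\sigma)\ge V$. Let $\mathcal P$ be the set of all words with digits at most $B$ which begin with $\omega_0$ and whose denominator first reaches $V$ at the last digit. Then $\sigma\in\mathcal P$, $q(\sigma)\le2BV$, and $\tau$ belongs to
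\[
\mathcal T:=\{\tau\in\mathcal B:U/(8B)\le q(\tau)\le4U\}.
\]
For $r<2Q$, the words in $\mathcal T$ satisfy the lower bounds on $q(\tau)$ in Lemmas \ref{nc} and \ref{nd}.

\emph{Step 1: passage to the torus.} For $\xi\in\R^2/\Z^2$ put
\[
F(\xi):=V^{-\beta}\sum_{\sigma\in\mathcal P}w(\sigma)e(v(\sigma)\cdot\xi),\qquad
F^*(\xi):=\sup_{\xi'\in\R^2}\frac{|F(\xi+\xi')|}{(1+V|\xi'|)^2}.
\]
Write $x^{-\beta}\psi(x)=\int\psi_1(t)e(tx)\,dt$ with a Schwartz function $\psi_1$. By \eqref{mult},
\[
S(\theta)=U^{-\beta}\sum_{\tau\in\mathcal T}w(\tau)\int\psi_1(t)F\bigl((\theta+t/X)u(\tau)\bigr)\,dt .
\]
Since $|u(\tau)|/X\ll1/V$, this gives
\begin{equation}\label{SF}
|S(\theta)|\ll\sum_{\tau\in\mathcal T}m(\tau)F^*(\theta u(\tau)).
\end{equation}
Cut the torus into squares $D$ of side $1/\lceil V\rceil$. The frequencies of $F$ lie in $[0,2BV]^2$, and each comes from at most two words. Using the convergence of $\sum_{\mathbf j\in\Z^2}(1+|\mathbf j|)^{-4}$, then the two-dimensional large sieve inequality \cite{Hx}, and then (A2), we get
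\begin{equation}\label{LS}
\sum_D\sup_D(F^*)^2\ll\sum_D\sup_D|F|^2\ll(BV)^2\int|F|^2\lesssim V^{2-2\delta'} .
\end{equation}

For each $r$, split $\mathcal T$ into the $O(\log X)$ classes
\[
\mathcal T_{r,H}:=\{\tau\in\mathcal T:\sqrt r/H<\ell_r(\tau)\le2\sqrt r/H\},\qquad H=1,2,4,\ldots
\]
Define a measure $\nu_H$ on the torus by
\[
\int\Phi\,d\nu_H:=X\sum_{Q\le r<2Q}\ \sum_{b\in(\Z/r\Z)^\times}\ \sum_{\tau\in\mathcal T_{r,H}}m(\tau)\int_{K\le1+X|y|<2K}\Phi\bigl((b/r+y)u(\tau)\bigr)\,dy .
\]
By Lemma \ref{nd} we have $m(\mathcal T_{r,H})\lesssim1/H$. Hence \eqref{SF} and the Cauchy--Schwarz inequality yield
\begin{equation}\label{CS}
X\int_{\mathfrak N(Q,K)}|S|^2\lesssim\sum_H\frac1H\int(F^*)^2\,d\nu_H .
\end{equation}

\emph{Step 2: the measure of a square.} We claim that
\begin{equation}\label{square}
\nu_H(D)\lesssim H(QK)^{-\delta}.
\end{equation}
Lift $D$ to $\R^2$. Call $\xi\in\mathbb Q^2$ relevant if
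\[
\xi\equiv bu(\tau)/r\bmod\Z^2\qquad\text{and}\qquad\xi+yu(\tau)\in D
\]
for some $r,b,\tau,y$ occurring in $\nu_H$. Then $\xi=\mathbf n/r$ has exact denominator $r$, because $u(\tau)$ is primitive.

All relevant points lie in a disc of radius $O(K/V)=O(Q^{-3/2})$. Three of them which are not collinear span a triangle of area at least $1/(16Q^3)$. Covering the disc by $O(1)$ smaller discs, we see that they lie on $O(1)$ lines. This is the classical simplex lemma. If $\xi=\mathbf n/r$ and $\xi'=\mathbf n'/r'$ are distinct relevant points, let $\mathbf z$ be the rotation of $r'\mathbf n-r\mathbf n'$ through a right angle. Then $\mathbf z\cdot\mathbf n\equiv0\bmod r$, so $\mathbf z\in L_r(\tau)$ for a word $\tau\in\mathcal T_{r,H}$ belonging to $\xi$. Therefore
\[
|\xi-\xi'|=\frac{|\mathbf z|}{rr'}\gg\frac1{HQ^{3/2}} .
\]
Consequently there are $O(H)$ relevant points.

Fix one of them, $\xi=\mathbf n/r$. Then $u(\tau)$ is a multiple of $\mathbf n$ modulo $r$, and $\tau$ determines $b$. For each $\tau$, the condition $yu(\tau)\in D-\xi$ confines $y$ to an interval of length $\ll1/(V|u(\tau)|)\lesssim1/X$. If $K\ge2$, then $|yu(\tau)|\ge K/(16BV)$, while $D-\xi$ has diameter $O(1/V)$. So $x(\tau)$ lies in an interval of length $\lesssim1/K$ which depends only on $D$ and $\xi$. For $K=1$ this is trivial. By Lemma \ref{nc}, the contribution of $\xi$ is $\lesssim(QK)^{-\delta}$, and \eqref{square} follows.

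Combining \eqref{LS}, \eqref{CS} and \eqref{square}, and using $V^2\le(QK)^3$, we obtain the bound $(QK)^{-\delta+3(1-\delta')}=(QK)^{-\kappa_0}$.
\end{proof}

\subsection{Transfer operators}
On the major arcs we need estimates of the type proved in \cite{Do,BV,BGS,MOW}. They have to be uniform in the complex weight $w$, so we give a direct proof.

Put $y_\omega:=q'/q$. By (A1), the iterates of the constant $1$ under the operator $f\mapsto\sum_a\rho(a)(a+x)^{-\beta}f(g_a(x))$ are comparable to $1$ and uniformly Lipschitz. A limit point of their Ces\`aro means is a positive Lipschitz function $h$ on $[0,1]$ fixed by this operator. Hence the functions
\[
\Pi_\omega(x):=m(\omega)(1+y_\omega x)^{-\beta}h(g_\omega(x))/h(x)
\]
satisfy $\sum_{\omega\in\N^k}\Pi_\omega=1$, $\Pi_\omega\asymp m(\omega)$ and $\Lip\Pi_\omega\ll m(\omega)$.

Let $\pi$ be a unitary representation of $GL_2(\Z)$ on a finite-dimensional space $\mathcal H$. For $\re s>-1$ and Lipschitz $f:[0,1]\to\mathcal H$ define
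\[
\LL_sf(x):=\frac1{h(x)}\sum_aw(a)(a+x)^{-\beta-s}\,\pi(g_a)\,(hf)(g_a(x)).
\]
With constants $c_\omega$ of modulus at most $1$, we then have
\begin{equation}\label{iter}
\LL_s^kf(x)=\sum_{\omega\in\N^k}\Pi_\omega(x)\,c_\omega\,(q+q'x)^{-s}\,\pi(g_\omega^T)f(g_\omega(x)).
\end{equation}
For real $t$ this gives $\|\LL_{it}^kf\|_\infty\le\|f\|_\infty$ and
\begin{equation}\label{LY}
\Lip(\LL_{it}^kf)\le C_0(1+|t|)\|f\|_\infty+2^{1-k}\Lip f .
\end{equation}
We use the norm $\|f\|_t:=\max\{\|f\|_\infty,\Lip f/(4C_0(1+|t|))\}$. In it, all powers of $\LL_{it}$ have norm at most $2$.

Let $\pi_r$ be the representation $(\pi_r(g)\Phi)(\mathbf z):=\Phi(\mathbf zg)$ on the functions of mean zero on the primitive row vectors modulo $r$, with the $\ell^2$ norm.

\begin{prop}\label{gap}
There are $\kappa\in(0,1/2)$ and $T>0$, depending only on $(\rho,\beta)$, with the following property. Let $|\re s|\le\kappa$ and $t:=\operatorname{Im}s$. If $|t|\ge T$, or if $\pi=\pi_r$ for some $r$, then $\sum_{k\ge0}\LL_s^k$ converges, is analytic in $s$, and has $\|\cdot\|_t$-norm $O(1+|t|)$, uniformly in $\pi$ and $w$.
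\end{prop}

\begin{proof}
We first show that, for some $c>0$,
\begin{equation}\label{axis}
\|\LL_{it}^k\|_t\ll(1+|t|)e^{-ck}\qquad\text{if $|t|\ge T-1$ or $\pi=\pi_r$.}
\end{equation}
Let $\|f\|_t\le1$.

\emph{Large $|t|$.} Take $k:=\lceil3\log_2|t|\rceil$. The function $hf$ varies by $O(t^{-2})$ on the cylinder of each $\omega\in\N^k$. Therefore $h\LL_{it}^kf=G+O(t^{-2})$, where
\[
G(x)=\sum_{\omega\in\N^k}m(\omega)(1+y_\omega x)^{-\beta-it}\,\mathbf x_\omega
\]
with constant vectors $\mathbf x_\omega$ of length $O(1)$. By Lemma \ref{basic}(3) and reversal, the $\omega\in\N^k$ for which $y_\omega$ lies in a given interval of length $1/|t|$ have mass $O(|t|^{-\delta})$. The same holds with $g_\omega(x)$ in place of $y_\omega$, for each $x$.

The derivative of $\log(1+yx)-\log(1+\tilde yx)$ is $(y-\tilde y)/((1+yx)(1+\tilde yx))$. Expanding the squares and integrating by parts once, we get
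\[
\int_0^1\bigl(|G|^2+t^{-2}|G'|^2\bigr)\ll\sum_{\omega,\tilde\omega\in\N^k}\frac{m(\omega)m(\tilde\omega)}{1+|t||y_\omega-y_{\tilde\omega}|}\ll|t|^{-\delta}\log|t| .
\]
Cut $[0,1]$ into $\lceil|t|\rceil$ equal intervals $I$. Since $\sup_I|G|^2\ll|t|\int_I(|G|^2+t^{-2}|G'|^2)$, we have $\sum_I\sup_I|G|^2\ll|t|^{1-\delta}\log|t|$. Hence
\[
|\LL_{it}^{2k}f(x)|^2\le\sum_{\omega\in\N^k}\Pi_\omega(x)\,|\LL_{it}^kf(g_\omega(x))|^2\ll|t|^{1-2\delta}\log|t| .
\]
By \eqref{LY} it follows that $\|\LL_{it}^{3k}\|_t\le|t|^{-(2\delta-1)/4}$ for $|t|\ge T-1$, provided $T$ is large. Iteration gives \eqref{axis} in this range.

\emph{The case $|t|\le T$ and $\pi=\pi_r$.} Put
\[
E_1:=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad E_2:=\begin{pmatrix}1&0\\-1&1\end{pmatrix}.
\]
We use Selberg's theorem in the following form (see \cite[Chapter 4]{Lu}). There is an absolute $\iota_0>0$ such that, in any unitary representation of a group $SL_2(\Z/N\Z)$ without non-zero invariant vectors, each unit vector is moved a distance at least $\iota_0$ by $E_1$ or by $E_2$.

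Let $\iota>0$ be small. Choose $k\ge3$, depending on $\iota$, $T$ and $C_0$, such that $f$ varies by at most $\iota$ on the cylinder of the word $1^{k-2}$. Fix $x$, and write \eqref{iter} as $\mathbf y=\sum\Pi_\omega(x)\mathbf y_\omega$ with $|\mathbf y_\omega|\le1$. Then
\[
\sum\Pi_\omega(x)|\mathbf y_\omega-\mathbf y|^2\le1-|\mathbf y|^2 .
\]
For the four words $\omega=(1^{k-2},b,a)$ with $a,b\in\{1,2\}$, the weight $\Pi_\omega(x)$ is bounded below in terms of $k$. So there is $c_1\in(0,\iota)$ such that $|\mathbf y|>1-c_1$ forces $|\mathbf y_\omega-\mathbf y|\le\iota$ for these words.

Suppose that $|\mathbf y|>1-c_1$. For the four words we have $\mathbf y_\omega=c_{ab}\,\pi(g_ag_b)\mathbf x+O(\iota)$, with $|c_{ab}|\le1$ and a common vector $\mathbf x$ of length at most $1$. Hence $|\mathbf x|=1-O(\iota)$, and up to $O(\iota)$ the vector $\mathbf x$ is an eigenvector of
\[
(g_1g_1)^{-1}g_1g_2=E_1\qquad\text{and}\qquad(g_1g_1)^{-1}g_2g_1=E_1^{-1}E_2^{-1}E_1 .
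\]
Thus $\pi(E_i)\mathbf x=z_i\mathbf x+O(\iota)$ with $|z_i|=1$. The relations $E_1E_2E_1=E_2E_1E_2$ and $(E_1E_2)^6=1$ show that $z_1$ and $z_2$ lie within $O(\iota)$ of the same twelfth root of unity $z$. There is a character $\chi$ of $SL_2(\Z)$ with $\chi(E_1)=\chi(E_2)=z$, and it factors through $SL_2(\Z/12\Z)$. In the representation $\bar\chi\otimes\pi_r$, both $E_i$ move $\mathbf x$ by $O(\iota)$.

This representation has no non-zero invariant vector. Indeed, let $\Phi(\mathbf zg)=\chi(g)\Phi(\mathbf z)$ with $\Phi\ne0$. The group $SL_2(\Z)$ is transitive on primitive rows, so $\Phi(0,1)\ne0$. As $E_1$ fixes $(0,1)$, we get $z=1$. Then $\Phi$ is constant and has mean zero, which is absurd. For small $\iota$ we have reached a contradiction to Selberg's theorem. Hence $\|\LL_{it}^kf\|_\infty\le1-c_1$, and \eqref{LY} gives $\|\LL_{it}^k\|_t\le\max(1-c_1,1/2)$. This completes the proof of \eqref{axis}.

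\emph{Leaving the axis.} Fix $t$ as in the proposition. On the disc $|s-it|\le1/2$ the operator $\LL_s$ is analytic in $s$, and $\|\LL_s\|_t\le C_1$ by (A1). The subharmonic function $\log\|\LL_s^k\|_t$ is thus at most $k\log C_1$ on the disc, and it is bounded by \eqref{axis} on the vertical diameter. Seen from a point within $\kappa$ of the centre, the curved boundary of either half-disc has harmonic measure $O(\kappa)$. For small $\kappa$ we therefore have $\|\LL_s^k\|_t\ll(1+|t|)e^{-ck/2}$ whenever $|s-it|\le2\kappa$. Now sum over $k$.
\end{proof}

For $(b,r)=1$ and $\re s>0$ put
\[
D_{b/r}(s):=\sum_qA(q)e(bq/r)q^{-s},\qquad\mathfrak a(r):=\mu(r)\prod_{p\mid r}\frac1{p^2-1}.
\]
By M\"obius inversion, $\mathfrak a(r)$ is the mean of $e(bz_2/r)$ over the primitive rows $(z_1,z_2)$ modulo $r$. So $\Phi(\mathbf z):=e(bz_2/r)-\mathfrak a(r)$ lies in the space of $\pi_r$, and its norm is at most $2r$. With $v(\omega_0)=(q_0',q_0)^T$, let
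\[
f_s(x):=h(x)^{-1}w(\omega_0)(q_0+q_0'x)^{-\beta-s}\,\pi_r(g_{\omega_0}^T)\Phi .
\]
By \eqref{mult}, the value of $h(0)\sum_k\LL_s^kf_s(0)$ at the row $(0,1)$ is $D_{b/r}(s)-\mathfrak a(r)D_0(s)$. In the same way, the trivial representation gives $D_0(s)$. Proposition \ref{gap} thus provides analytic continuations to $|\re s|\le\kappa$ with
\begin{equation}\label{cont}
D_{b/r}(s)-\mathfrak a(r)D_0(s)\ll r(1+|t|)\quad(t\in\R),\qquad D_0(s)\ll|t|\quad(|t|\ge T).
\end{equation}

\subsection{Completion of the proof}
Put $R:=X^{\kappa/20}$ and $s_0:=1/\log X$. Let $\Gamma$ be the polygonal path through $-\kappa-iT$, $s_0-iT$, $s_0+iT$, $-\kappa+iT$, and define
\begin{equation}\label{M}
M(x):=\frac1{2\pi i}\int_\Gamma D_0(s)x^{s-1}\,ds .
\end{equation}
By Lemma \ref{basic}(1) and \eqref{cont}, we have $M^{(j)}(x)\ll_jX^{-1-j}\log X$ on $[X/2,4X]$.

Let $\mathfrak M$ be the union of the disjoint arcs $\{b/r+y:|y|\le R/X\}$ with $r\le R$ and $(b,r)=1$. For $|y|\le R/X$ and $|\re s|\le\kappa$, three integrations by parts give
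\[
\Psi_y(s):=\int\psi(x/X)e(yx)x^{s-1}\,dx\ll X^{\re s}R^3(1+|t|)^{-3}.
\]
By Mellin inversion, $2\pi i\,S(b/r+y)$ is the integral of $D_{b/r}\Psi_y$ over $\re s=s_0$. We move the contour to $\re s=-\kappa$ wherever \eqref{cont} permits. On $\mathfrak M$ this yields
\begin{equation}\label{major}
S(b/r+y)=\mathfrak a(r)\int\psi(x/X)M(x)e(yx)\,dx+O(R^4X^{-\kappa}).
\end{equation}

Let $c_r(q)$ denote the Ramanujan sum. Comparing Euler factors gives $\SG(q)=\sum_r\mathfrak a(r)c_r(q)$. Let $\SG_R$ be the part of this sum with $r\le R$. Since $|c_r(q)|\le(r,q)$,
\begin{equation}\label{ram}
\sum_{q<2X}|\SG(q)-\SG_R(q)|\ll XR^{-1}\log X .
\end{equation}
Put $\Delta(q):=\psi(q/X)(A(q)-\SG_R(q)M(q))$ and $J(y):=\sum_q\psi(q/X)M(q)e(yq)$. Then
\[
\widehat\Delta(\theta):=\sum_q\Delta(q)e(\theta q)=S(\theta)-\sum_{r\le R}\mathfrak a(r)\sum_{b\in(\Z/r\Z)^\times}J(\theta-b/r).
\]
For $|y|\le1/2$, Poisson summation shows that $J(y)$ equals the integral in \eqref{major} up to $O(X^{-10})$, and that $J(y)\ll_j(1+X|y|)^{-j}\log X$ for all $j$. Hence $\widehat\Delta\ll R^{-16}$ on $\mathfrak M$, which has measure $O(R^3/X)$. Off $\mathfrak M$, the double sum contributes $O(1/R)$ to $X\int|\widehat\Delta|^2$.

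By Dirichlet's approximation theorem, the complement of $\mathfrak M$ is covered by the $O(\log^2X)$ sets $\mathfrak N(Q,K)$ with $R/2<QK\le2\sqrt X$. Parseval's identity and Proposition \ref{minor} now give
\[
\Bigl(\sum_q|\Delta(q)|\Bigr)^2\ll X\int_0^1|\widehat\Delta|^2\lesssim R^{-\kappa_0}.
\]
Since $\kappa$ and $\kappa_0$ do not depend on $\eps$, this saves a power of $X$ once $\eps$ is small. Together with \eqref{ram}, this proves Theorem \ref{main}.\qed

\section{Proofs of Theorems \ref{thm1} and \ref{thm2}}

Let $f$ be either $\Lambda'-\zeta(2)$ or $\lambda$. The classical prime number theorem \cite[Chapter 6]{MV} and the identity $\varphi(q)/q=\sum_{d\mid q}\mu(d)/d$ give
\begin{equation}\label{PNT}
\sum_{q\le x}f(q)\SG(q)\ll xe^{-c\sqrt{\log x}} .
\end{equation}
In this section $c>0$ may change from line to line.

\begin{proof}[Proof of Theorem \ref{thm2}]
Take $\rho$ as in Lemma \ref{adm}, and apply Theorem \ref{main} to $w(a):=\rho(a)e(\vartheta a)$. By \eqref{PNT} and partial summation,
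\[
\sum_{X\le q<2X}f(q)A(q)\ll e^{-c\sqrt{\log X}},
\]
uniformly in $\vartheta\in[0,1]$. Integration against $e(-n\vartheta)$ selects the words in $\W_n$. Summing over $X=2^jX_0$, we obtain for $X_0\ge2$
\[
\sum_{\substack{\omega=\omega_0\tau\in\W_n\\ q(\omega)\ge X_0}}m(\omega)f(q(\omega))\ll e^{-c\sqrt{\log X_0}} .
\]
For $\beta=2$ take $X_0=n$. By \eqref{size}, no word is omitted. For $\beta<2$ take $X_0=e^{nP(\beta)/4}$. Then the omitted words contribute $O(e^{-nP(\beta)}X_0^2\log X_0)$, which is exponentially small. In both cases,
\begin{equation}\label{level}
\sum_{\omega=\omega_0\tau\in\W_n}m(\omega)f(q(\omega))\ll\epsilon_n .
\end{equation}
Now let $\omega_0$ be empty and divide by $m(\W_n)$. Lemma \ref{adm} gives the first assertion.

Let $\beta<2$ and $\iota>0$. We have $\mathbb E_{n,\beta}\,q^t=Z_n(\beta-t)/Z_n(\beta)$, and $P$ is differentiable at $\beta$ with $P'(\beta)<0$. Markov's inequality for small positive and negative $t$ therefore gives $c(\iota)>0$ with
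\begin{equation}\label{LD}
\mathbb P_{n,\beta}\bigl(\bigl|\log q-|P'(\beta)|n\bigr|>\iota n\bigr)\ll e^{-c(\iota)n}.
\end{equation}
As $\log q\le n$ on $\W_n$, the second assertion follows from the first.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Take $\beta=0$, so that $m(\omega)=2^{-\|\omega\|}$. For $n>\|\omega_0\|+1$, a word $\omega\in\W_n$ begins with $\omega_0$ if and only if $x(\omega)$ lies in the cylinder of $\omega_0$. If $x$ is rational, then outside a finite set the indicator function of $[0,x]$ is a finite integer combination of indicator functions of cylinders. This follows by induction on the length of the expansion of $x$. Hence \eqref{level} gives
\[
\sum_{\omega\in\W_n,\ x(\omega)\le x}f(q(\omega))=o(2^n).
\]
By Section \ref{stern}, this shows that the sum of $f(\st(j))$ over odd $j\le N$ is $o(N)$ along $N=y2^n$, for each fixed dyadic rational $y\in[1,2]$. These $y$ are dense and $f$ is bounded below, so the same holds along all $N$. Using $\st(2j)=\st(j)$, we conclude that
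\[
\sum_{1\le j\le N}\lambda(\st(j))=o(N),\qquad\sum_{1\le j\le N}\Lambda'(\st(j))\sim\zeta(2)N .
\]
Finally, apply \eqref{LD} to the odd part of $j$. For each $\iota>0$ it gives $|\log\st(j)-\alpha\log_2N|\le\iota\log N$ for all but $O(N^{1-c})$ integers $j\le N$. Since $\log\st(j)\ll\log N$ throughout, the number of primes is asymptotic to $\zeta(2)N/(\alpha\log_2N)$.
\end{proof}

\begin{rem}
A zero-free half-plane for $\zeta$, such as that of \cite{OAI}, gives a power saving in \eqref{PNT}. The same proof then yields Theorem \ref{thm2} with $\epsilon_n=e^{-cn}$ for $\beta<2$ and $\epsilon_n=n^{-c}$ for $\beta=2$.
\end{rem}

\section{Proof of Theorem \ref{thm3}}

Split $\widetilde Z_n(s)$ into dyadic blocks $q\asymp X$, with either sharp or smooth cut-offs. Since $\|\omega\|\le q(\omega)$, each block is eventually constant in $n$. To prove convergence it thus suffices to bound the blocks by a negative power of $X$, uniformly in $n$ and locally uniformly in $s$.

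Within a block we may assume $n\ll X$. The condition $\|\omega\|\le n$ is then detected by integrating $e(\vartheta\|\omega\|)$ against a Dirichlet kernel of $L^1$ norm $O(\log X)$. So we may drop this condition and insert a weight $w(\omega)$ with $|w|\le1$. In this section $\eps>0$ is arbitrarily small and may change from line to line.

\subsection{Proof of part (1)}
Let $\eta$ be given by Theorem \ref{main} for $\rho=1$ and $\beta=2$, and put $\Theta_0:=\max(1/2,1-\eta)$. If $\zeta$ has no zero in $\re s>\Theta$, then $\sum_{q\le x}\lambda(q)\ll x^{\Theta+\eps}$ (by the argument of \cite[\S14.2, \S14.25]{Ti}). Hence also $\sum_{q\le x}\lambda(q)\SG(q)\ll x^{\Theta+\eps}$. Theorem \ref{main} and partial summation give
\[
\sum_{X\le q<2X}\lambda(q)q^{2-s}A(q)\ll X^{2-\re s}\bigl(X^{-\eta}+X^{\Theta-1+\eps}\bigr)\ll X^{1+\Theta+\eps-\re s},
\]
which proves convergence.

Conversely, locally uniform convergence implies that \eqref{limit} is holomorphic in $\re s>1+\Theta$. There the factors $\zeta(s)$, $\zeta(2s-2)$ and $\zeta(2s)$ are finite and non-zero. So $\zeta(s-1)$ cannot vanish.\qed

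\subsection{Proof of part (2)}
Let $\psi$ be smooth and supported in $[1/2,4]$, and put $f(q):=\lambda(q)\psi(q/X)$. The factor $(q/X)^{-s}$ can be absorbed into $\psi$, so we have to show that
\begin{equation}\label{goal}
\sum_\omega w(\omega)f(q(\omega))\ll X^{(4+2\Theta)/3+\eps}.
\end{equation}
Let $\chi$ be a Dirichlet character modulo $d$. By Littlewood's argument \cite[\S14.2]{Ti}, the hypothesis gives $L(2s,\chi^2)/L(s,\chi)\ll(d(1+|\operatorname{Im}s|))^\eps$ in $\re s\ge\Theta+\eps$. Hence, for $g\in\N$ and $d\ll X^2$,
\begin{equation}\label{char}
\sum_l\chi(l)f(gl)l^{it}\ll(X/g)^\Theta\bigl(X(1+|t|)\bigr)^\eps .
\end{equation}

Put $W:=X^{2(1-\Theta)/3}$, and write $\omega=\sigma\tau$, where $\tau$ is the shortest suffix with $q(\tau)\ge W$. Let $\Sigma_U$ be the part of \eqref{goal} with $U\le q(\tau)<2U$, where $W\le U\le4X$. There are $O((X/U)^2)$ choices for $\sigma$. There are $O(UW)$ choices for $\tau$, since $\tau=a\tau'$ with $q(\tau')<W$ and $a\le2U/q(\tau')$. By \eqref{mult} and the Cauchy--Schwarz inequality,
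\begin{equation}\label{disp}
|\Sigma_U|^2\ll\Bigl(\frac XU\Bigr)^2\sum_{u,\tilde u}|C(u,\tilde u)|,\qquad
C(u,\tilde u):=\sum_{v\in\Z^2,\ 0\le v_1\le v_2}f(v\cdot u)\overline{f(v\cdot\tilde u)},
\end{equation}
where $u=(p,q)^T$ and $\tilde u=(\tilde p,\tilde q)^T$ run through the vectors $u(\tau)$. Clearly $C(u,u)\ll(X/U)^2$.

Let $u\ne\tilde u$ and $d:=|\det(u,\tilde u)|\le4U^2$. Both vectors are primitive, so $u\equiv b\tilde u\bmod d$ for a unit $b$. The map $v\mapsto(v\cdot u,v\cdot\tilde u)$ is a bijection from $\Z^2$ onto the lattice
\[
L_{d,b}:=\{(l,\tilde l)\in\Z^2:l\equiv b\tilde l\bmod d\}.
\]
In particular, $(p,\tilde p)$ and $(q,\tilde q)$ form a basis of $L_{d,b}$ whose vectors have length $O(U)$. A lattice of covolume $d$ with such a basis has $O(U^2/d)$ vectors of length $O(U)$. Given $(q,\tilde q)$, the condition $0<p\le q$ leaves at most two choices for $(p,\tilde p)$. So each $(d,b)$ comes from $O(U^2/d)$ pairs $(u,\tilde u)$.

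The condition $0\le v_1\le v_2$ restricts $\log(l/\tilde l)$ to an interval. On the support of $f$, the values of $\log(l/\tilde l)$ are bounded, and distinct values are $\gg X^{-2}$ apart. We can thus replace the indicator function of the interval by a trapezoidal function with Fourier transform $O(k(t))$, where $k(t):=\min(1,|t|^{-1},X^2t^{-2})$. This gives
\[
|C(u,\tilde u)|^2\ll\log X\int k(t)|C_{d,b}(t)|^2\,dt,\qquad
C_{d,b}(t):=\sum_{(l,\tilde l)\in L_{d,b}}f(l)\overline{f(\tilde l)}\,(l/\tilde l)^{it}.
\]
Sorting by $g=(l,d)=(\tilde l,d)$, we find
\[
C_{d,b}(t)=\sum_{g\mid d}\frac1{\varphi(d/g)}\sum_{\chi\bmod d/g}\bar\chi(b)\Bigl|\sum_l\chi(l)f(gl)l^{it}\Bigr|^2 .
\]
Orthogonality, \eqref{char} and $\varphi(d)\le g\,\varphi(d/g)$ give $\sum_b|C_{d,b}(t)|^2\ll X^{4\Theta}(X(1+|t|))^\eps$. Summing over $d$ with the multiplicity $O(U^2/d)$, we obtain
\[
\sum_{u\ne\tilde u}|C(u,\tilde u)|^2\ll U^2X^{4\Theta+\eps}.
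\]
There are $O((UW)^2)$ pairs, so a second application of Cauchy--Schwarz in \eqref{disp} yields
\[
|\Sigma_U|^2\ll\Bigl(\frac XU\Bigr)^2UW\Bigl(\frac{X^2}{U^2}+UX^{2\Theta+\eps}\Bigr)\ll\frac{X^4}{W^2}+WX^{2+2\Theta+\eps}.
\]
By the choice of $W$, summation over dyadic $U$ proves \eqref{goal}.\qed

\section{A Diophantine application}\label{Dio}

Let $\mathcal A\subset\N$ be finite, and let $\delta_{\mathcal A}$ be the Hausdorff dimension of the set of infinite continued fractions with digits in $\mathcal A$. Let $N_{\mathcal A}(q)$ be the number of words over $\mathcal A$ with denominator $q$. Zaremba conjectured that $N_{\mathcal A}(q)>0$ for all $q$ if $\mathcal A=\{1,\ldots,5\}$. The preprints of Shkredov \cite{Sh} and Zhang \cite{Zh} obtain this conclusion for very large alphabets. For small alphabets, Kan \cite{Ka1} showed that almost every locally admissible $q$ occurs if $\delta_{\mathcal A}>0.7807\ldots$, with multiplicity $\gg q^{2\delta_{\mathcal A}-1.001}$. Theorem \ref{main} lowers this threshold and replaces the lower bound by an asymptotic formula.

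\begin{thm}\label{Zar}
Suppose that $\{1,2\}\subset\mathcal A$ and $\delta_{\mathcal A}>3/4$. Then there are $C,\eta>0$ such that
\[
\sum_{q\le X}\bigl|N_{\mathcal A}(q)-C\varphi(q)q^{2\delta_{\mathcal A}-2}\bigr|\ll X^{2\delta_{\mathcal A}-\eta},
\]
and $N_{\mathcal A}(q)>0$ for all but $O(X^{1-\eta})$ integers $q\le X$.
\end{thm}

\begin{rem}
The theorem covers $\{1,2,3,4\}$ and $\{1,2,3,5\}$, of dimensions $0.788\ldots$ and $0.770\ldots$ (see \cite{PV}). For the second alphabet, Kan \cite{Ka3} had shown that $\gg X^{0.99}$ denominators up to $X$ occur.
\end{rem}

\begin{proof}[Proof of Theorem \ref{Zar}]
Let $w=\rho$ be the indicator function of $\mathcal A$, let $\beta:=2\delta_{\mathcal A}$, and let $\omega_0$ be empty. Condition (A1) follows from Bowen's formula for the dimension and \eqref{mult}. By Lemma \ref{basic}(1), whose proof uses only (A1), condition (A2) holds with $\delta=\delta_{\mathcal A}$ and any $\delta'\in(3/4,\delta_{\mathcal A})$. It remains to evaluate \eqref{M}, which is a classical argument.

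Take $\pi$ trivial. By \eqref{LY} and Hennion's theorem \cite{He}, the essential spectral radius of $\LL_{it}$ is at most $1/2$. The analytic Fredholm theorem therefore continues $(1-\LL_s)^{-1}$, and with it $D_0$, meromorphically across the imaginary axis. A pole at $it$ requires $\LL_{it}f=f$ for some $f\ne0$. By \eqref{iter}, the closed set on which $|f|$ is maximal is mapped into itself by $g_1$ and $g_2$. So it contains their fixed points $x_1=1/\gamma$ and $x_2=\sqrt2-1$. Equality in the triangle inequality at these points gives $x_1^{it}=x_2^{it}=1$. As $x_1$ and $x_2$ are multiplicatively independent, $t=0$.

By (A1) we have $D_0(s)\asymp1/s$ for small real $s>0$. Hence the pole at $0$ is simple, with residue $C'>0$. Moving $\Gamma$ across it gives $M(x)=C'/x+O(x^{-1-c})$ for some $c>0$. Since $A(q)=N_{\mathcal A}(q)q^{-2\delta_{\mathcal A}}$, the first assertion follows from Theorem \ref{main} by dyadic summation, with $C=\zeta(2)C'$. The second follows from the first after decreasing $\eta$, because $\varphi(q)\gg q/\log\log(3q)$.
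\end{proof}

\end{document}
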